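\documentclass[10pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip,titlesec}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\titleformat{\section}{\large\bfseries}{\thesection}{1em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{0.5em}{}[]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Ocal}{\mathcal{O}}

\title{\Large Near-Optimal Collective Exploration of Arbitrary Graphs\\ with Local Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A team of $k$ agents starts from one vertex of an unknown graph with $m$ edges, whose farthest vertex is at distance $D$. Traversing every edge takes $\Omega(m/k+D)$ rounds, even with a map. Algorithms within a polylogarithmic factor of this bound were recently found for trees under unrestricted communication. For graphs with cycles, no comparable speed-up was known unless the team is larger than the graph.

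We give a deterministic algorithm that is within a factor $\mathrm{polylog}(k+D)$ of optimal on every graph and for every team size, and that uses only local communication. Anonymous agents that communicate through whiteboards, and whose moves are scheduled by an adversary, explore in $(m+kD)\,\mathrm{polylog}(k+D)$ moves. In a labelled graph with $n$ vertices, synchronous agents that leave no marks and communicate only when they meet visit all vertices in $(n/k+D)\,\mathrm{polylog}(k+D)$ rounds.

The main difficulty is that separate groups may unknowingly explore the same region. We limit the rate at which each group may increase its effort. A volume-growth argument then shows that at most half of all work is duplicated.
\end{abstract}

\section{Introduction}
Collective exploration asks whether $k$ mobile agents can search an unknown environment about $k$ times faster than one. Fraigniaud, G\k{a}sieniec, Kowalski and Pelc \cite{FGKP} posed the question for trees, both for centrally controlled agents and for agents that communicate locally. A line of work starting with Cosson's tree-mining game \cite{Cos} has answered it, up to a polylogarithmic factor, for centrally controlled agents on trees \cite{CM26}. This paper treats arbitrary graphs without central control.

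\subsection{Main result} Let $G$ be a connected simple graph with $n\ge2$ vertices and $m$ edges, and let $D$ be the largest distance from the starting vertex. Put
\[
\Lambda=\log_2\bigl(D+\min\{k,n\}\bigr).
\]
Thus $\Lambda\le\log_2(k+D)$ and $\Lambda\le\log_2(2n)$. The two models below are defined in Section~\ref{sec:models}.

\begin{theorem}\label{th:main}
There are deterministic algorithms, using no prior knowledge of $G$, with the following guarantees for every $G$ and every $k$.
\begin{enumerate}[label=(\alph*)]
\item In the synchronous face-to-face model, the agents visit all vertices and return to the start within
\[
\Ocal\bigl(\Lambda^{19}\,n/k+\Lambda^{16}D\bigr)\quad\text{rounds}.
\]
\item In the asynchronous whiteboard model, under every schedule, the agents traverse all edges and write a map of $G$ at the start within
\[
\Ocal\bigl(\Lambda^{19}\,m+\Lambda^{16}\,kD\bigr)\quad\text{moves}.
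\]
\end{enumerate}
\end{theorem}

A team that knows $G$ needs $\Omega(n/k+D)$ rounds in (a), and $\Omega(m+k(D-1))$ moves in (b) under the round-robin schedule. A factor of $\Omega(\Lambda/\log\Lambda)$ is unavoidable for deterministic algorithms, even on trees and with central control \cite{DLS}. The worst-case price of not knowing the graph is therefore $\Lambda^{\Theta(1)}$, with or without cycles and with or without central control.

The theorem has two limitations. The exponents are large, and we have not optimized them. Also, $\Lambda$ depends on $D$, whereas the classical competitive ratio is a function of $k$ alone. Our ratio is $\mathrm{polylog}(k)$ when $D\le2^{\mathrm{polylog}(k)}$, and it is $o(k)$ when $\log D=o(k^{1/19})$. We do not prove an $o(k)$ ratio uniformly in $D$.

\subsection{Competitive analysis of collective exploration} For trees, the first algorithm had competitive ratio $\Ocal(k/\log k)$ and used whiteboards \cite{FGKP}. Cosson \cite{Cos} introduced the asynchronous setting and broke this barrier under unrestricted communication. Cosson and Massouli\'e improved the ratio to $\Ocal(\sqrt k)$ \cite{CM24} and then to $\Ocal(\log^2k)$ \cite{CM26}. A recursive algorithm of Ortolf and Schindelhauer \cite{OS14} has a subpolynomial ratio which, like ours, depends on the size of the instance.

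For asynchronous agents with whiteboards, Cosson and Massouli\'e \cite{CM25} explore trees in $2n+\Ocal(k2^kD)$ moves, and obtain ratio $\Ocal(k/\log k)$. They conjecture an exponential gap between distributed and centralized exploration. By Theorem~\ref{th:main}(b), any instances that force a distributed ratio of $k^{\Omega(1)}$ must have depth $2^{k^{\Omega(1)}}$.

Much less is known for arbitrary graphs, where the existence of an $o(k)$ ratio is listed as open in \cite{CM26}. Running a tree algorithm on the tree of first discoveries does not suffice, because that tree can be far deeper than $D$. Dereniowski, Disser, Kosowski, Paj\k{a}k and Uzna\'nski \cite{DDKPU} explore in $\Ocal(D)$ rounds in the face-to-face model, using $k=Dn^{1+\epsilon}$ agents. Parallel rotor walks cover a graph in $\Ocal(mD/\log k)$ rounds \cite{DKPU}. There are also results for two agents \cite{Cos2} and for grids with rectangular obstacles \cite{OS12}. Table~\ref{table} compares the main bounds.

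\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{||l|lll||}
\hline
 & Graphs & Communication & Ratio, up to a constant\\
\hline\hline
\cite{FGKP} & trees & whiteboards, synchronous & $k/\log k$\\
\cite{Cos} & trees & unrestricted & $k/\exp(\sqrt{\ln2\ln k})$\\
\cite{CM26} & trees & unrestricted & $\log^2k$\\
\cite{CM25} & trees & whiteboards, asynchronous & $k/\log k$\\
\cite{DDKPU} & all & face-to-face, synchronous & $1$, if $k\ge Dn^{1+\epsilon}$\\
This work & all & face-to-face, synchronous & $\log^{19}(k+D)$\\
This work & all & whiteboards, asynchronous & $\log^{19}(k+D)$\\
\hline
\end{tabular}
\caption{Guarantees for collective exploration.}\label{table}
\end{table}

Several of our tools are classical. We group vertices by ball growing \cite{Awe85,AP}, and share the resulting delays by multiplicative weights \cite{AHK}. Recursion on distance scales appears in \cite{Awe89,OS14} and in the synchronizer of Ghaffari and Trygub \cite{GT}, where every vertex is itself a processor. Weights that decay exponentially with distance are familiar from \cite{MPX}. Our allocation of agents is a local relative of the regularized allocations in \cite{CM24,BCC,CM26}. The new ingredients are the budgeted recursion with its bound on duplicated work, and a scheduler that loses almost nothing per level of recursion under asynchrony.

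\subsection{Notations and definitions}\label{sec:models} The graph is $G=(V,E)$, its distance is $d$, and all agents start at $s$. As usual in this area, memory and computation are unrestricted.

In the \emph{synchronous face-to-face model} \cite{DDKPU}, the graph is \emph{labelled}: vertices have distinct identifiers, and an agent sees those of its vertex and of all its neighbors. Agents have distinct names. In each round, every agent crosses an edge or waits. Agents communicate only when they are at the same vertex, and they leave no marks.

In the \emph{asynchronous whiteboard model}, which extends that of \cite{CM25} to graphs, vertices and agents are anonymous and $k$ is unknown. Each vertex has an initially blank whiteboard, and its edges are numbered by local ports. In a move, an adversary activates one agent. That agent sees the degree and its entry port, reads and writes the whiteboard, and crosses an edge. The adversary may stop activating an agent forever.

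\subsection{Preliminaries} We work with labelled graphs until Section~\ref{sec:anonymous}. A \emph{map} is a finite connected set $K\ni s$ of vertices, together with their neighbor lists. Its \emph{frontier} $\partial K$ consists of the neighbors of $K$ outside $K$. Let $G_K$ be the graph on $K\cup\partial K$ formed by the edges that meet $K$, and let $d_K$ be its distance. The \emph{clearance} of a vertex is
\[
\phi_K(v)=d(v,V\setminus K),
\]
which is infinite if $K=V$. For $v$ in $G_K$ we have $\phi_K(v)=d_K(v,\partial K)$, so the clearance can be read from the map. As $K$ grows, $\phi_K$ cannot decrease and $d_K$ cannot increase.

\begin{lemma}\label{lem:advance}
Let $K\subseteq K'$ be maps with $K\ne V$, let $x$ be a vertex of $G_K$, and let $r\ge1$. Suppose that $\phi_{K'}(y)\ge r$ for all $y\in\partial K$ with $d_K(x,y)<\phi_K(x)+r$. Then $\phi_{K'}(x)\ge\phi_K(x)+r$.
\end{lemma}
\begin{proof}
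Otherwise some path of length less than $\phi_K(x)+r$ joins $x$ to $V\setminus K'$. Let $y$ be its first vertex outside $K$. The part up to $y$ lies in $G_K$, so the hypothesis applies to $y$. That part has length at least $\phi_K(x)$, so the rest has length less than $r$. This contradicts $\phi_{K'}(y)\ge r$.
\end{proof}

The construction has one parameter $\lambda$, a power of two with $\lambda\ge2^{10}$. It will be $\Ocal(\Lambda)$. Set
\[
N=2^\lambda,\qquad M=\lambda^4,\qquad M^+=M+4\lambda^3,\qquad r_j=M^j,\qquad f_0=1,\qquad f_j=\frac{r_j}{2\lambda}\quad(j\ge1).
\]
We only use levels $j$ with $r_j\le N$, so that $j\le\lambda/40$. The following form of ball growing is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:groups}
Let $A$ be a nonempty set of at most $2N$ points of a metric space, with positive weights $\omega$, and let $g>0$. One can partition $A$ into a \emph{stalled} set of weight at most $\omega(A)/\lambda$ and one or more \emph{groups}. Each group lies within distance $2\lambda^2g$ of one of its points, called its center. Different groups are at distance more than $g$.
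\end{lemma}

\subsection{Paper outline} Section~\ref{sec:calls} describes exploration as a recursive procedure whose parallel calls never communicate. Agents play no role there. Section~\ref{sec:agents} shows how agents execute the procedure, and proves Theorem~\ref{th:main}.

\section{Exploration by independent calls}\label{sec:calls}

A call of level $j$ receives a set of vertices, each with a budget. For each of them, it must either increase the clearance by $r_j$ or do enough work to use up the budget. It proceeds in at most $M^+$ stages, each made of parallel calls of level $j-1$.

There are up to $\lambda/40$ levels, so we cannot afford to lose a constant factor at each level. This is why $M^+$ is so close to $M=r_j/r_{j-1}$, and why only an $\Ocal(1/\lambda)$ fraction of the work may be duplicated per level.

\subsection{Description of a call}

\paragraph{Coins.} Work is measured in coins. A \emph{coin} is a pair $(i,v)$ of a level and a vertex, and a map $K$ \emph{covers} it if $\phi_K(v)\ge r_i$. Coins of level $0$ count visited vertices. Coins of higher levels pay for long journeys that end at a small unexplored region.

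\paragraph{Input.} A call of level $j$ receives a map $K$, a vertex $h$ of $G_K$ called its \emph{hub}, and a nonempty set $X$ of vertices of $G_K$ called \emph{requests}. Each request $x$ has a real \emph{budget} $b_x$. The input is \emph{valid} if
\begin{equation}\label{eq:valid}
r_j\le|K|,\qquad \sum_{x\in X}b_x\le N,\qquad\text{and}\qquad
b_x\ge f_j,\quad \phi_K(x)\le2r_{j+1},\quad d_K(h,x)\le48\lambda^3r_{j+1}\quad(x\in X).
\end{equation}

\paragraph{Output.} The call returns a map $K'\supseteq K$ and a multiset of coins. Each copy of a coin is divided among the requests in nonnegative \emph{shares} that sum to $1$. The \emph{bill} $\beta_x$ of a request is the sum of its shares.

\paragraph{Procedure.} Write $r=r_j$ and $f=f_j$. All choices are made by a fixed deterministic rule.
\begin{enumerate}
\item \emph{Choose a net.} For $x\in X$, let $Y_x=\{y\in\partial K:d_K(x,y)<\phi_K(x)+r\}$. Choose a maximal subset $U$ of $\bigcup_xY_x$ whose pairwise $d_K$-distances are at least $2f-1$. Call $x$ a \emph{sponsor} of $u\in U$ if $d_K(u,Y_x)\le2f-2$. For each $u\in U$, fix a set $P_u$ of $f$ vertices within $d_K$-distance $f-1$ of $u$. Such a set exists because $G_K$ is connected and $|K|\ge f$. The sets $P_u$ are disjoint.

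\item \emph{Launch jobs.} Consider each $u\in U$ in turn. If some sponsor $x$ has so far paid less than $b_x$ in total, then $x$ pays $f$ to $u$, and $u$ becomes an active \emph{job}. Otherwise $u$ is discarded. For a job $u$, let $w_u$ be the total payment it has received and $\sigma_u$ the sum of the shares it holds. Initially $w_u=f$ and $\sigma_u=0$. Set the current map $\widehat K$ to $K$.

\item \emph{Run stages.} While some job is active, perform the following \emph{stage}.
\begin{enumerate}
\item If $j=0$, \emph{probe} every active job in parallel, that is, obtain its neighbor list and add it to $\widehat K$.

If $j\ge1$, apply Lemma~\ref{lem:groups} to the active jobs, with metric $d_{\widehat K}$ and $g=24\lambda r$. A job that has been stalled in $q$ earlier stages has weight $2^q$. For every group, in parallel, make a call of level $j-1$ with map $\widehat K$. Its hub is the center of the group, and its requests are the jobs $u$ of the group, with budgets $w_u/\lambda^2$. When all these calls have returned, replace $\widehat K$ by the union of their maps. Each job keeps the shares that it was assigned as a request.

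\item Consider each active job $u$ in turn.
\begin{itemize}
\item[--] If $\phi_{\widehat K}(u)\ge r+2f-2$, then $u$ is \emph{completed}. It receives one whole copy of each coin $(j,v)$ with $v\in P_u$.
\item[--] Otherwise, if $\sigma_u>w_u$, its sponsors make further payments until $w_u=\sigma_u$. A sponsor $x$ contributes only while its total payment is below $b_x$. If the sponsors cannot make up the difference, $u$ is \emph{dropped}.
\end{itemize}
Completed and dropped jobs cease to be active.
\end{enumerate}

\item \emph{Return.} Return $\widehat K$ and all copies of coins held by the jobs. The shares of each job are divided among its sponsors in proportion to what they paid to it.
\end{enumerate}
The calls or probes made in step 3(a) are the \emph{children} of the call. The hub of a probe is the probed vertex.

\subsection{Progress of a call}

\begin{proposition}\label{prop:call}
A call of level $j$ with valid input terminates, and all its recursive calls have valid inputs. Moreover:
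\begin{enumerate}[label=(\roman*)]
\item It has at most $M^+$ stages. Each stage has between $1$ and $2N$ children, whose hubs are within $d_K$-distance $\ell_j=50\lambda^7r_j$ of $h$.
\item At the end, $w_u\le\sigma_u\le\frac52w_u$ for every job $u$.
\item Every request satisfies $\beta_x\le5b_x$. It also satisfies $\beta_x\ge b_x$ or $\phi_{K'}(x)\ge\phi_K(x)+r_j$.
\item Every returned coin has level at most $j$, and is covered by $K'$ but not by $K$. If $x$ has a positive share of a copy of $(i,v)$, then
\[
d_{K'}(x,v)\le\phi_K(x)+5r_j\le3r_{j+1}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $j$. Each request pays at most $b_x+f\le2b_x$. Hence $\sum_uw_u\le2N$, and there are at most $2N$ jobs. There is at least one job, since the sets $Y_x$ are nonempty. At the start of every stage, an active job satisfies
\begin{equation}\label{eq:active}
w_u=\max\{f,\sigma_u\}\le2N,\qquad \phi_{\widehat K}(u)<r+2f-2\le(1+1/\lambda)r.
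\end{equation}
For $j\ge1$, the budgets of a child are each at least $f_j/\lambda^2\ge f_{j-1}$, and they sum to at most $2N/\lambda^2\le N$. Its requests lie within $2\lambda^2g=48\lambda^3r$ of its hub. Together with \eqref{eq:active}, this shows that its input is valid.

\emph{Proof of (i).} If $x$ sponsors $u$, then
\begin{equation}\label{eq:sponsor}
d_K(x,u)\le\phi_K(x)+2r.
\end{equation}
The hub of a child is a job, so its distance from $h$ is at most $(48\lambda^3+3)r_{j+1}\le\ell_j$.

For $j=0$ there is one stage. Let $j\ge1$, and suppose that $u$ is still active after $t$ stages. By (iii) for the children, each of these stages is of at least one of three kinds.
\begin{itemize}
\item[--] The clearance of $u$ grew by at least $r_{j-1}$. By \eqref{eq:active}, this happened at most $M+\lambda^3$ times.
\item[--] The quantity $\sigma_u$ grew by at least $\max\{f,\sigma_u\}/\lambda^2$. After $\lambda^2$ such stages, $\sigma_u\ge1$. Every further one multiplies $\sigma_u$ by at least $1+\lambda^{-2}$. As $\sigma_u\le2N$, there were at most $\lambda^2+(\lambda^2+1)\ln(2N)\le\lambda^3$ such stages.
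\item[--] The job was stalled. The total of the weights $2^q$ over all jobs starts at no more than $2N$, and each stage multiplies it by at most $1+1/\lambda$. So $u$ was stalled at most $\lambda+1+1.5\,t/\lambda$ times.
\end{itemize}
Thus $t\le M+2\lambda^3+\lambda+1+1.5\,t/\lambda$. This is false for $t=M^+$, so no job is active after $M^+$ stages.

\emph{Proof of (ii).} Let $w$ be the value of $w_u$ at the start of the last stage of $u$. During that stage, $\sigma_u$ gains at most $5w/\lambda^2$ from a child, and at most $f\le w$ from completion. By \eqref{eq:active}, it ends at no more than $\frac52w\le\frac52w_u$. A dropped job has $\sigma_u>w_u$. A completed job gains $f$ and receives no further payment, so \eqref{eq:active} gives $\sigma_u\ge w_u$.

\emph{Proof of (iii).} By (ii), the bill of $x$ is between $1$ and $\frac52$ times its total payment. Hence $\beta_x\le5b_x$. If $\beta_x<b_x$, then $x$ paid less than $b_x$. In that case every point of $U$ sponsored by $x$ was launched and none was dropped, so all were completed. By maximality of $U$, each $y\in Y_x$ is within $2f-2$ of one of them. Therefore $\phi_{K'}(y)\ge r$, and Lemma~\ref{lem:advance} applies.

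\emph{Proof of (iv).} If $u$ is completed and $v\in P_u$, then $\phi_K(v)\le f-1<r$ and $\phi_{K'}(v)\ge r+f-1\ge r$. For coins returned by children, the statement about covering follows by induction. In both cases, a job with a positive share of $(i,v)$ is within $d_{K'}$-distance $3r$ of $v$. Adding \eqref{eq:sponsor} gives the distance bound.
\end{proof}

\subsection{Duplicated work} Two groups that are far apart in the known graph may be close in $G$, and may then collect the same coins. Each such event reveals a shortcut. We show that one of the two jobs involved gains many nearby jobs, which cannot happen to it often.

Fix a call of level $j\ge1$, and let $J$ be the set of all its jobs, active or not. For $u\in J$, define
\[
\Psi_u=\sum_{y\in J}2^{-d_{\widehat K}(u,y)/(6r)}.
\]
This quantity lies in $[1,2N]$ and never decreases. Say that $u$ is \emph{beaten} in a stage if there is a job $u'$ in another group such that:
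\begin{itemize}
\item[--] in step 3(a), both $u$ and $u'$ receive positive shares of copies of the same coin;
\item[--] at the start of the stage, $\Psi_{u'}\ge\Psi_u$.
\end{itemize}

\begin{lemma}\label{lem:beaten}
Each job is beaten in at most $4\lambda$ stages.
\end{lemma}
\begin{proof}
Suppose that $u$ is beaten by $u'$. Before the stage, their distance exceeds $24\lambda r$. After it, their distance is at most $6r$, by Proposition~\ref{prop:call}(iv).

For $y\in J$, let $\alpha_y$ and $\alpha'_y$ be its terms in $\Psi_u$ and $\Psi_{u'}$ before the stage. One of the two distances to $y$ exceeds $12\lambda r$, so $\min\{\alpha_y,\alpha'_y\}\le N^{-2}$. After the stage, the term of $y$ in $\Psi_u$ is at least
\[
\max\{\alpha_y,\alpha'_y/2\}\ge\alpha_y+\alpha'_y/2-N^{-2}.
\]
Summing over $y$, the new value of $\Psi_u$ is at least $\frac32\Psi_u-2/N\ge\frac54\Psi_u$. This can occur at most $\log_{5/4}(2N)\le4\lambda$ times.
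\end{proof}

Treat probes as calls of level $-1$. For a call $T$ of level $j\ge0$, let $\rho(T)$ be the number of coins it returns, counted with multiplicity, and let $\nu(T)$ be the number of distinct ones. Let $C_i$ be the number of calls of level $i$ in its recursion, including $T$ itself.

\begin{proposition}\label{prop:work}
Every call $T$ of level $j\ge0$ with valid input satisfies
\[
\rho(T)\le2\nu(T)\qquad\text{and}\qquad\sum_{i=-1}^{j}M^iC_i\le\lambda^2\rho(T).
\]
\end{proposition}
\begin{proof}
We show by induction that $\rho(T)-\nu(T)\le(20j/\lambda)\rho(T)$. Since $j\le\lambda/40$, this gives the first inequality. The coins of level $j$ have no duplicates, because the sets $P_u$ are disjoint. This settles $j=0$.

Let $j\ge1$, and suppose that a coin is returned by $q\ge2$ children. By Proposition~\ref{prop:call}(iv), they all belong to the same stage. Among the jobs with a positive share of this coin, take one with the largest $\Psi$ at the start of that stage. In each of the other $q-1$ children, a whole copy of the coin is held by beaten jobs.

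The sum of $q-1$ over all coins is therefore at most the total of the bills that jobs receive in stages where they are beaten. By Lemma~\ref{lem:beaten} and Proposition~\ref{prop:call}(ii)--(iii), this total is at most
\[
\sum_{u\in J}4\lambda\cdot\frac{5w_u}{\lambda^2}\le\frac{20}{\lambda}\sum_{u\in J}\sigma_u=\frac{20}{\lambda}\rho(T),
\]
where $w_u$ and $\sigma_u$ have their final values. By induction, duplicates within single children contribute at most $(20(j-1)/\lambda)\rho(T)$. This completes the induction.

For the second inequality, a call of level $i\ge0$ has at least one job. By Proposition~\ref{prop:call}(ii), it returns at least $f_i\ge M^i/(2\lambda)$ copies of coins. All copies are passed up to $T$, so $M^iC_i\le2\lambda\rho(T)$. Each probe yields one copy, so $C_{-1}\le\rho(T)$. Summing over the $j+2\le\lambda/2$ levels gives the result.
\end{proof}

\section{From Independent Calls to Collective Exploration}\label{sec:agents}

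We first consider asynchronous agents in a labelled graph with whiteboards. The record of a call is kept at its hub, under a name that gives its position in the recursion. The first agent to arrive creates the record from the input, which it carries. No agent ever waits for another.

\subsection{Shifts and trips} Put $Q=\lambda^3$ and $Q^+=Q+\lambda^2$. Every call $T$ has a \emph{progress} $\pi_T$, which lies in $[0,Q]$ while $T$ is unfinished and equals $Q+1$ afterwards. A probe finishes as soon as an agent sent to it acts at its hub.

Let $T$ have level at least $0$. For each child $c$ of the current stage, the record of $T$ contains the largest value $a_c$ of $\pi_c$ reported so far, initially $0$. The child is \emph{open} while $a_c<Q+1$. When no child is open, the agent at the hub has all their outputs. It then computes the next stage or finishes $T$. During the $q$-th stage, define
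\[
Z=\sum_{c\text{ open}}e^{-a_c/\lambda},\qquad
p_c=\frac{e^{-a_c/\lambda}}{Z},\qquad
\pi_T=\gamma\Bigl((q-1)Q^++\lambda\ln\frac{2N}{Z}\Bigr),\qquad\text{where }\gamma=\frac{Q}{M^+Q^+}.
\]
Set $p_c=0$ when $c$ is not an open child of the current stage. We have
\[
0\le\lambda\ln(2N/Z)\le Q+1+\lambda\ln(2N)\le Q^+.
\]
So $\pi_T$ never decreases, and it is at most $Q$ until $T$ finishes.

An agent works on $T$ in \emph{shifts}, which begin and end at the hub. A shift \emph{succeeds} as soon as $T$ is finished or $\pi_T$ has increased by $1$ since the shift began. Until it has succeeded or made $M$ trips, the agent repeats the following \emph{trip}.
\begin{enumerate}
\item For each open child $c$, let $z_c$ be the number of trips to $c$ that are under way and whose shifts have not succeeded. Choose an open child minimizing $z_c/p_c$.
\item Walk to the hub of $c$ along a shortest known path, and perform one shift on $c$.
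\item Walk back and report $\pi_c$, together with the output of $c$ if it has finished.
\end{enumerate}
To compute the numbers $z_c$, the hub lists the trips under way, each with the value of $\pi_T$ at the start of its shift. A shift on a probe makes no trips. By Proposition~\ref{prop:call}(i), a shift at level $j$ takes at most $t_j$ moves, where
\begin{equation}\label{eq:length}
t_{-1}=0,\qquad t_j=M(2\ell_j+t_{j-1})=100(j+1)\lambda^{11}r_j.
\end{equation}

\subsection{Analysis of the number of shifts} We allow any interleaving of the operations at a hub: beginning a shift, starting a trip, reporting, and ending a shift. Shifts have bounded length, so any finite execution extends to one in which all shifts that began have ended. We analyze such executions.

The \emph{gain} of a shift is $1$ if it succeeds, and otherwise is the increase of $\pi_T$ during the shift. Let $S_T$ be the number of shifts on $T$, and let $\Gamma_T$ be their total gain.

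\begin{lemma}\label{lem:gain}
If $T$ has $C$ children over all its stages, then
\[
\sum_{c\text{ child of }T}\Gamma_c\le e^{6/\lambda}M\,\Gamma_T+3S_T+(Q+1)C.
\]
\end{lemma}
\begin{proof}
For the analysis, let each report raise $a_c$ continuously to its new value. The trip ends once this is done. While $a_c$ rises, $d\pi_T=\gamma p_c\,da_c$. All other changes of $\pi_T$ are upward jumps.

Call a shift on $T$ \emph{live} from its beginning until it succeeds or ends, and let $z(t)$ be the number of live shifts at time $t$. The continuous increase of $\pi_T$ while a shift is live is at most the gain of that shift. Hence
\begin{equation}\label{eq:live}
\sum_c\int z\,p_c\,da_c\le\Gamma_T/\gamma.
\end{equation}

Call a trip to $c$ \emph{young} while it is under way, its shift is live, and $a_c$ has risen by less than $1$ since it started. Let $y_c(t)$ be the number of young trips to $c$. When a trip starts, $a_c\le\min\{Q,\pi_c\}$. When it ends, $a_c$ is at least the value that it reported. So during the trip, $a_c$ rises by at least the gain of the corresponding shift on $c$. A shift on $T$ ceases to be live during at most one of its trips. Therefore
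\begin{equation}\label{eq:young}
\sum_c\Gamma_c\le S_T+\sum_c\int y_c\,da_c.
\end{equation}

Consider a time $t$ at which $a_c$ is rising and $y_c(t)\ge1$. Let $t_0$ be the start of the most recent trip to $c$ that is young at $t$. The other young trips were counted in $z_c$ at time $t_0$. Since $c$ minimized $z_c/p_c$,
\[
y_c(t)-1\le z_c(t_0)\le p_c(t_0)\sum_{c'\text{ open}}z_{c'}(t_0)\le p_c(t_0)\,z(t_0).
\]
On $[t_0,t]$, the value $a_c$ rises by less than $1$ and $Z$ does not increase. Thus $p_c(t_0)\le e^{1/\lambda}p_c(\tau)$ for all $\tau\in[t_0,t]$. Also, $z(t_0)$ is at most $z(t)$ plus the number of shifts that cease to be live in $[t_0,t]$. It follows that
\[
y_c(t)\le1+e^{1/\lambda}\Bigl(z(t)p_c(t)+\sum_{\tau\le t}p_c(\tau)\,\mathbf 1\bigl[a_c(t)<a_c(\tau)+1\bigr]\Bigr).
\]
Here $\tau$ runs, with multiplicity, over the times at which shifts cease to be live.

Integrate this inequality against $da_c$ and sum over $c$. The first term contributes at most $(Q+1)C$. By \eqref{eq:live}, the second contributes at most $e^{1/\lambda}\Gamma_T/\gamma$. Each $\tau$ contributes at most $e^{1/\lambda}\sum_cp_c(\tau)\le2$. Finally,
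\[
e^{1/\lambda}/\gamma=e^{1/\lambda}M(1+4/\lambda)(1+1/\lambda)\le e^{6/\lambda}M.
\]
Substituting into \eqref{eq:young} proves the lemma.
\end{proof}

Consider now a call $T$ of level $j$ with hub $s$, on which agents keep beginning shifts until it finishes. Define its \emph{cost} to be $S_Tt_j$. This bounds the number of moves made for $T$ and all its descendants.

\begin{proposition}\label{prop:cost}
If $k'$ agents take part in $T$, its cost is $\Ocal\bigl(\lambda^{16}k'r_j+\lambda^{18}\rho(T)\bigr)$.
\end{proposition}
\begin{proof}
For $-1\le i\le j$, sum over the calls $T'$ of level $i$ in the recursion to define
\[
s_i=M^i\sum_{T'}S_{T'},\qquad g_i=M^i\sum_{T'}\Gamma_{T'},\qquad g^*=\max_ig_i.
\]
Every shift has gain $1$ or makes $M$ trips, and every shift on a probe has gain $1$. Hence $s_i\le g_i+s_{i-1}$ and $s_{-1}=g_{-1}$. It follows that $s_i\le\lambda g^*$ for all $i$. Lemma~\ref{lem:gain} now gives
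\[
g_{i-1}\le e^{6/\lambda}g_i+3\lambda g^*/M+(Q+1)M^{i-1}C_{i-1}.
\]
We iterate this inequality, using $e^{6(j+1)/\lambda}\le2$ and Proposition~\ref{prop:work}:
\[
g^*\le2\bigl(g_j+3\lambda^2g^*/M+(Q+1)\lambda^2\rho(T)\bigr).
\]
The shifts of one agent on $T$ are disjoint in time, and all begin before $T$ finishes. Their gains therefore sum to at most $Q+1$, so $g_j\le(Q+1)k'r_j$. As $6\lambda^2/M\le1/2$, we obtain
\[
S_Tr_j=s_j\le\lambda g^*\le4\lambda(Q+1)\bigl(k'r_j+\lambda^2\rho(T)\bigr).
\]
By \eqref{eq:length}, $t_j\le100\lambda^{12}r_j$, and the result follows.
\end{proof}

\subsection{The exploration algorithm} Each agent increments a counter $\kappa$ at $s$ when it is first activated. Start with $K=\{s\}$. While $\partial K\ne\emptyset$, repeat the following.
\begin{enumerate}
\item Let $\lambda\ge2^{10}$ be the least power of two such that $N=2^\lambda\ge\bigl(\phi_K(s)+\min\{\kappa,|K|\}\bigr)^2$.
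\item Let $j$ be the largest integer with $r_j\le\phi_K(s)$.
\item Make a call of level $j$ with map $K$, hub $s$, and the single request $s$ with budget $N$. Replace $K$ by the returned map.
\end{enumerate}
These are the \emph{main calls}. The agent that finishes one sets up the next. An agent that is at $s$ between two shifts begins a shift on the current main call. The inputs satisfy \eqref{eq:valid}, because $r_j\le\phi_K(s)\le\min\{|K|,\sqrt N\}$ and $\phi_K(s)<r_{j+1}$.

We bound the cost of reaching any given distance. This also gives a guarantee for finding a target at unknown distance, even in an infinite graph with finite degrees.

\begin{theorem}\label{th:local}
Let $R\ge1$, let $n_R$ be the number of vertices within distance $6R$ of $s$, and put $\Lambda_R=\log_2(R+\min\{k,n_R\})$. The main calls made until $K$ contains every vertex within distance $R$ of $s$ have total cost
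\[
\Ocal\bigl(\Lambda_R^{19}\,n_R+\Lambda_R^{16}\,kR\bigr).
\]
\end{theorem}
\begin{proof}
These calls begin with $r_j\le\phi_K(s)\le R$. By Proposition~\ref{prop:call}(iv), the vertices of their coins lie within distance $6R$ of $s$. Every vertex added to $K$ yields a coin, so $|K|\le n_R$. Thus $\lambda$, which never decreases, is always $\Ocal(\Lambda_R)$.

Fix one value of $\lambda$. There are at most $\lambda n_R$ relevant coins, and no two main calls return the same one. By Proposition~\ref{prop:work}, the main calls with this value satisfy $\sum_T\rho(T)\le2\lambda n_R$. To bound $\sum_Tk'r_j$, we split them into three classes using Proposition~\ref{prop:call}(iii).
\begin{itemize}
\item[--] The call increases $\phi_K(s)$ by at least $r_j$. The values $r_j$ of these calls sum to at most $2R$.
\item[--] We have $\rho(T)\ge N$ and $k'\le\sqrt N$. Then $k'r_j\le N\le\rho(T)$.
\item[--] We have $\rho(T)\ge N$ and $k'>\sqrt N$. The returned map contains the vertex of every returned coin, so its size is at least $\nu(T)/\lambda\ge N/(2\lambda)>\sqrt N$. Also $\kappa\ge k'$ when the call finishes. The next main call, if there is one, therefore has a larger $\lambda$. So this class contains at most one call.
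\end{itemize}
Hence $\sum_Tk'r_j\le3kR+2\lambda n_R$. By Proposition~\ref{prop:cost}, the calls with this value of $\lambda$ cost $\Ocal(\lambda^{19}n_R+\lambda^{16}kR)$ in total. Summing over the powers of two $\lambda$ proves the theorem.
\end{proof}

Taking $R=D$, the cost of the whole exploration is
\begin{equation}\label{eq:total}
\Ocal\bigl(\Lambda^{19}n+\Lambda^{16}kD\bigr).
\end{equation}

\subsection{Exploration without marks}

\begin{proof}[Proof of Theorem~\ref{th:main}(a)]
We run the same algorithm in lockstep, with $\kappa=k$. Agents wait when necessary, so that each of the two walks in a trip at level $j$ takes exactly $\ell_j$ rounds, and each shift at level $j$ takes exactly $t_j$ rounds. All $k$ agents begin their shifts on a main call together.

Suppose that a set of agents begins shifts on a call $T$ together, and carries the records of $T$ and of its descendants. They choose their trips in the order of their names. Those who choose the same child $c$ leave together, taking the records of $c$ and of its descendants. They begin their shifts on $c$ together, so the same description applies to $c$. After $2\ell_j+t_{j-1}$ rounds, all agents working on $T$ are back at its hub with the updated records. They all report, and then choose their next trips.

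The record of a call is thus used only when all agents working on that call are at its hub. While no agent works on the call, its record is carried with that of its parent. No whiteboard is needed, and the operations form an execution covered by our analysis. A main call $T$ lasts $(S_T/k)\,t_j$ rounds and ends with all agents at $s$. Dividing \eqref{eq:total} by $k$ gives the bound.
\end{proof}

\subsection{Exploration of anonymous graphs}\label{sec:anonymous}

\begin{proof}[Proof of Theorem~\ref{th:main}(b)]
The agents name the vertices as they go. The name of $s$ is the empty sequence. The first agent activated at any other vertex writes there the name of the vertex it came from, followed by the port it left by. Each name describes a walk from $s$ to its vertex, so names are distinct.

Let $G^*$ be obtained by subdividing every edge of $G$ twice. Denote by $(v,p)$ the new vertex next to $v$ on its port $p$. The agents simulate the algorithm on the labelled graph $G^*$. An agent simulated at $(v,p)$ is physically at $v$, and the whiteboard of $(v,p)$ is stored at $v$. Moves are simulated as follows.
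\begin{itemize}
\item[--] To go from $v$ to $(v,p)$, the agent crosses port $p$ and comes back. This reveals the name of the other neighbor of $(v,p)$.
\item[--] To go between the two new vertices of an edge, it crosses that edge once.
\item[--] To go from $(v,p)$ to $v$, it needs no physical move.
\end{itemize}
Every physical schedule induces a schedule on $G^*$, and each simulated move takes at most two physical moves. Visiting all vertices of $G^*$ traverses all edges of $G$, and the final map is at $s$.

The graph $G^*$ has $n+2m\le\min\{4m,n^2\}$ vertices, all within distance $3D+1$ of $s$. Its parameter $\Lambda$ is therefore within a constant factor of that of $G$. Applying \eqref{eq:total} to $G^*$ completes the proof.
\end{proof}

\appendix
\section{Ball growing used in Section~\ref{sec:calls}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:groups}]
Give each point $u$ the weight $\omega'(u)=\omega(u)+\omega(A)/|A|$. The total is $2\omega(A)$, which is at most $4N$ times the weight of any one point.

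While points remain, choose one of them as a center. Let $B_i$ be the set of remaining points within distance $ig$ of it. Take the least $i\ge0$ such that
\[
\omega'(B_{i+1})\le\Bigl(1+\frac1{2\lambda}\Bigr)\omega'(B_i).
\]
Then $(1+\frac1{2\lambda})^i\le4N$, so $i\le(2\lambda+1)\ln(4N)\le2\lambda^2$. Make $B_i$ a group, stall $B_{i+1}\setminus B_i$, and remove $B_{i+1}$.

Every point that remains is at distance more than $g$ from this group. Over the whole process, the stalled points have weight at most $\omega'(A)/(2\lambda)=\omega(A)/\lambda$.
\end{proof}

\end{document}
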